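\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wh}{\mathsf{W}}
\newcommand{\Ho}{\mathsf{H}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Energy of the intermediate state]{Energy of the intermediate state in type-I superconducting plates}
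\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider, in 3D Ginzburg-Landau theory, a thick type-I superconducting plate in a perpendicular magnetic field equal to any fixed fraction of the critical one. The flux then crosses the sample through branching normal domains. We obtain the first correction to the bulk energy with its sharp constant, and derive by $\Gamma$-convergence the sharp interface model that selects the domains. Both results hold for every value $\kappa<1/\sqrt2$ of the Ginzburg-Landau parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

A wide superconducting plate cannot expel a perpendicular magnetic field. The way the flux goes through depends on the Ginzburg-Landau (GL) parameter $\kappa$ of the material:
\begin{itemize}
\item If $\kappa>1/\sqrt2$ (type II), it is carried by separate quantized vortices;
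\item If $\kappa<1/\sqrt2$ (type I), walls between normal and superconducting regions have a positive tension $\sigma$. The flux gathers in large normal domains, where the field takes its critical value $h$. This is the \emph{intermediate state}.
\end{itemize}
We deal with the latter case. Landau~\cite{La} predicted that in a plate of large thickness $T$ the domains branch as they approach the faces. Per unit area, domains of width $\ell$ cost about $\sigma T/\ell$ in walls and $h^2\ell^2/T$ in bending of the field lines. One thus expects $\ell\sim T^{2/3}$ and a correction of order $(\sigma h)^{2/3}T^{1/3}$ to the bulk energy.

Upper and lower bounds of this order were proved for a sharp interface model in~\cite{CKO,CCKO}. Conti, Otto and Serfaty~\cite{COS} extended them to the GL functional, for $\kappa\le1/2$ and fields small compared with $h$. The constants in these bounds do not match. Conti, Goldman, Otto and Serfaty~\cite{CGOS} went beyond scaling laws when both $\kappa$ and the applied field tend to zero. The domains then shrink to lines and the limit is a branched transport problem. The question of what happens when neither parameter vanishes was taken up by Cosenza, Goldman and Zilio~\cite{CGZ}. As a first step they treated a 2D cross-section, in which there is no branching, and obtained the perimeter functional. Here we solve the 3D problem, for all $\kappa<1/\sqrt2$ and all fields between $0$ and $h$.

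\medskip

Lengths are measured in units of the penetration depth. We fix
\[
h=\frac{\kappa}{\sqrt2}\in\Big(0,\frac12\Big),\qquad \phi\in(0,1),\qquad b=\phi h,
\]
where $b$ is the applied field. The sample is $\Om=\T_L^2\times(0,T)$, with $\T_L^2=\R^2/L\Z^2$ and $bL^2\in2\pi\N$. The GL functional is
\begin{equation}\label{eq:GL}
\G[\psi,A]=\int_\Om\Big\{|\nabla_A\psi|^2+h^2\big(1-|\psi|^2\big)^2\Big\}+\int_{\T_L^2\times\R}|B-be_3|^2,
\end{equation}
with $\nabla_A=\nabla-iA$ and $B=\curl A$. Both $\psi$ and $A$ are locally $H^1$, the field $A-bx_1e_2$ is $L$-periodic in $x_1$ and $x_2$, and
\begin{equation}\label{eq:per}
\psi(x+Le_1)=e^{ibLx_2}\psi(x),\qquad \psi(x+Le_2)=\psi(x).
\end{equation}
We also require $|\psi|\le1$. By truncation this does not change the infimum, which we call $E^{\rm GL}$. Primes on vectors and differential operators denote horizontal components. We set
\[
\E[\psi,A]:=\G[\psi,A]-h^2\phi(2-\phi)L^2T,
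\]
and call \emph{almost minimizers} configurations with $\G=E^{\rm GL}+o(L^2T^{1/3})$.

Two simplified problems enter the results. The first is the planar wall of Ginzburg and Landau:
\begin{equation}\label{eq:1D}
\begin{gathered}
\ddot f=a^2f-2h^2f(1-f^2),\qquad \ddot a=f^2a\qquad\mbox{on }\R,\\
(f,a)(-\infty)=(1,0),\qquad (f,\dot a)(+\infty)=(0,h).
\end{gathered}
\end{equation}
By~\cite{CHMO}, this system has a smooth solution with $0<f\le1$, $\dot f\le0$ and $a>0$, unique up to translation. Its tension is
\begin{equation}\label{eq:sigma}
\sigma=\sigma(\kappa):=2\int_\R\big(\dot f^2-a^2f^2\big)\,\diff t,
\end{equation}
which is positive and finite (Lemma~\ref{lem:cost}).

The second problem describes the domains. Let $\omega$ be a flat 2D torus or an open square, and write $y=(y',z)\in\omega\times(0,1)$. A \emph{pattern} on $\omega$ is a pair $(\chi,m)$, where $\chi$ is the indicator function of a subset of $\omega\times(0,1)$ (the normal phase) and $m\in L^2(\omega\times(0,1);\R^2)$, such that
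\begin{equation}\label{eq:pattern}
(1-\chi)m=0,\qquad \int\big\{(\chi-\phi)\dd_z\xi+m\cdot\nabla'\xi\big\}=0\quad\mbox{for all }\xi\in C_c^\infty(\omega\times[0,1]).
\end{equation}
The first condition is the Meissner effect. The second says that $\dd_z\chi+\dive' m=0$ and that $\chi\rightharpoonup\phi$ at both faces, which forces branching. The energy of a pattern is
\begin{equation}\label{eq:F}
\F_{\sigma,h}[\chi,m]:=\sigma\int_{\omega\times(0,1)}|D'\chi|+h^2\int_{\omega\times(0,1)}|m|^2.
\end{equation}
The first integral is the perimeter of the horizontal slices, integrated in $z$. Finally let
\begin{equation}\label{eq:c}
c(\phi):=\inf\big\{\lambda^{-2}\F_{1,1}[\chi,m]\ :\ \lambda>0,\ (\chi,m)\mbox{ is a pattern on }\T_\lambda^2\big\}.
\end{equation}

\begin{teo}[\textbf{Sharp form of Landau's branching law}]\label{teo:main}\mbox{}\\
Let $0<\kappa<1/\sqrt2$ and $0<\phi<1$. Then $0<c(\phi)<\infty$ and, as $T\to\infty$ and $L/T^{2/3}\to\infty$,
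\begin{equation}\label{eq:main}
\frac{E^{\rm GL}}{L^2}=h^2\phi(2-\phi)\,T+c(\phi)\,(\sigma h)^{2/3}\,T^{1/3}+o(T^{1/3}).
\end{equation}
Moreover, almost minimizers store one third of the correction in the horizontal field:
\begin{equation}\label{eq:third}
\frac1{L^2}\int_\Om|B'|^2=\frac13\,c(\phi)\,(\sigma h)^{2/3}\,T^{1/3}+o(T^{1/3}).
\end{equation}
\end{teo}

Behind this expansion is a description of the sample on the scale of the domains. Given a length $\ell$ with $\ell/T^{2/3}\to1$, we put $x=(\ell y',Tz)$ and define
\begin{equation}\label{eq:rescale}
\chi_T(y):=1-|\psi(x)|^2,\qquad \beta_T(y):=\frac{B_3(x)}h,\qquad m_T(y):=\frac{T}{h\ell}B'(x).
\end{equation}
For a test function $\xi$ we write $\xi_T(x):=\xi(y)$. As we recall in Section~\ref{sec:lower}, $\E$ is the integral of a nonnegative density $e$, given by~\eqref{eq:e}.

\begin{teo}[\textbf{Derivation of the sharp interface model}]\label{teo:gamma}\mbox{}\\
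Let $\kappa,\phi$ be as above and fix $\lambda>0$. Let $T\to\infty$ and $L=\lambda\ell$, with $\ell/T^{2/3}\to1$.
\begin{enumerate}
\item If $\E[\psi,A]=O(\ell T)$, then along a subsequence $\chi_T\to\chi$ in $L^1$ and $m_T\rightharpoonup m$ in $L^2$, where $(\chi,m)$ is a pattern on $\T_\lambda^2$, and
\[
\liminf\,(\ell T)^{-1}\E[\psi,A]\ge\F_{\sigma,h}[\chi,m].
\]
\item Every pattern of finite energy on $\T^2_\lambda$ is the limit, in the same sense, of configurations with $(\ell T)^{-1}\E[\psi,A]\to\F_{\sigma,h}[\chi,m]$.
\item For almost minimizers, the limit in {\rm(1)} minimizes $\F_{\sigma,h}$, $m_T\to m$ strongly in $L^2$, and for all $\xi\in C(\T_\lambda^2\times[0,1])$
\begin{equation}\label{eq:local}
\frac1{\ell T}\int_\Om\xi_T\,e\longrightarrow\sigma\int\xi\,|D'\chi|+h^2\int\xi\,|m|^2.
\end{equation}
\end{enumerate}
\end{teo}

\begin{remark}(Universality.)\mbox{}\\
The material enters the correction in~\eqref{eq:main} only through the factor $(\sigma h)^{2/3}$. The function $c(\phi)$ is the same for all type-I superconductors. We characterize it by~\eqref{eq:c} but do not compute it in closed form. We make no claim on the rate of convergence, nor on uniformity as $\kappa$ or $\phi$ approach the ends of their ranges.
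\end{remark}

\begin{remark}(Origin of the method.)\mbox{}\\
The strategy comes from the work of Correggi and Rougerie~\cite{CR3}, based on~\cite{CR1,CR2}, on the subleading geometric term in surface superconductivity. They integrate by parts against a \emph{potential function}, the primitive of the current of the optimal 1D profile. The positivity of an associated \emph{cost function} then gives a lower bound that is both sharp and local. Matching it with a global upper bound shows how the energy is distributed.

Our walls are not attached to a boundary, so no normal coordinate is available. We therefore read the potential function as a function of $|\psi|$. Multipliers depending on $|\psi|$ already appear in~\cite{CGOS,CGZ}, where they lead to Modica-Mortola bounds~\cite{MM} whose constant is not optimal at fixed $\kappa$. In~\cite{CGZ} the tension is defined by a 2D cell problem and conjectured to be one-dimensional. For us the 1D form is an auxiliary step towards the 3D limit.
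\end{remark}

\begin{remark}(Trial states and wide plates.)\mbox{}\\
The main difficulty is item (2) of Theorem~\ref{teo:gamma}. A pattern may contain infinitely many thin tubes, and their fluxes are not quantized. As in~\cite{CDL,Po}, we mollify the limit object directly instead of first approximating it by regular ones. We then quantize all fluxes at once, using the integrality theorem for network flows~\cite{HK} and Whitney forms~\cite{Wh}.

The passage from Theorem~\ref{teo:gamma} to Theorem~\ref{teo:main}, by comparing free and periodic lateral conditions, follows the plan used by Otto and Viehmann~\cite{OV} for uniaxial ferromagnets. Their model has neither the Meissner constraint nor flux quantization.
\end{remark}

In Section~\ref{sec:1D} we study the 1D wall. Section~\ref{sec:lower} turns this into local lower bounds on the energy density. Section~\ref{sec:upper}, the core of the paper, constructs trial states and completes the proof of Theorem~\ref{teo:gamma}. Theorem~\ref{teo:main} is deduced in Section~\ref{sec:wide}.

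\section{The 1D Wall and its Cost Function}\label{sec:1D}

Let $(f,a)$ solve~\eqref{eq:1D}. At $-\infty$ both functions converge and their second derivatives tend to zero, so their first derivatives tend to zero too. Hence $0<\dot a<h$ by convexity, and the first integral of~\eqref{eq:1D} reads
\begin{equation}\label{eq:first}
\dot f^2-a^2f^2=h^2(1-f^2)^2-\dot a^2.
\end{equation}
The potential function is
\[
F(t):=\int_t^\infty af^2=h-\dot a(t).
\]

\begin{lem}[\textbf{Positivity of the cost function}]\label{lem:cost}\mbox{}\\
We have $-\dot f>af$ on $\R$. Thus $F=\Phi(f)$ for a function $\Phi\in C([0,1])\cap C^\infty((0,1))$ with $\Phi(0)=0$, $\Phi(1)=h$ and $0<\dot\Phi(\rho)<\rho$. The functions
\[
K(\rho):=1-\frac{\dot\Phi(\rho)^2}{\rho^2},\qquad W(\rho):=h^2(1-\rho^2)^2-\big(h-\Phi(\rho)\big)^2
\]
are positive and bounded on $(0,1)$, and
\begin{equation}\label{eq:sigma2}
\sigma=2\int_0^1\sqrt{KW}\,\diff\rho .
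\end{equation}
\end{lem}

\begin{proof}
Put $v=\dot f+af$ and $w=\dot a-h(1-f^2)$. Then~\eqref{eq:first} becomes
\[
(af-\dot f)\,v=\big(\dot a+h(1-f^2)\big)\,w.
\]
Both prefactors are positive, so $v$ and $w$ have the same sign. Moreover
\[
\dot w=f\big((1-2h)af+2hv\big).
\]
Since $h<1/2$, we get $\dot w>0$ wherever $w\ge0$. If $w(t_0)\ge0$, then $w$ is strictly increasing on $[t_0,\infty)$, contradicting $w(+\infty)=0$. Hence $w<0$ and $v<0$.

It follows that $f$ is a diffeomorphism from $\R$ onto $(0,1)$, and that $\dot\Phi(f)=af^2/|\dot f|\in(0,f)$. By~\eqref{eq:first},
\[
W(f)=\dot f^2-a^2f^2=K(f)\dot f^2>0.
\]
The substitution $\rho=f(t)$ gives~\eqref{eq:sigma2}.
\end{proof}

For the upper bound we need profiles of finite width. Their energy density is
\[
e^{\rm 1D}[f,a]:=\dot f^2+a^2f^2+4h\,af\dot f+\big(\dot a-h(1-f^2)\big)^2\ge0.
\]

\begin{lem}[\textbf{Walls of finite width}]\label{lem:trunc}\mbox{}\\
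For every $\tilde\sigma>\sigma$ there are $M\ge1$ and smooth functions $\tilde f:\R\to[0,1]$, $\tilde a:\R\to\R$ such that $(\tilde f,\tilde a)=(1,0)$ for $t\le-M$, $(\tilde f,\tilde a)=(0,ht)$ for $t\ge M$, and $\int_\R e^{\rm 1D}[\tilde f,\tilde a]\le\tilde\sigma$.
\end{lem}

\begin{proof}
Since $\dot f<-af$ and $a$ grows linearly, $f$ has Gaussian decay at $+\infty$, and so does $F\le f^2/2$. Thus $a(t)-ht$ has a limit, which we make zero by a translation. Also $\dot f\to0$ by~\eqref{eq:first}. From~\eqref{eq:first} and $\dot F=-af^2$ we find
\[
e^{\rm 1D}[f,a]=2\big(\dot f^2-a^2f^2\big)+2\frac{\diff}{\diff t}\big(a(hf^2-F)\big),
\]
so that $\int e^{\rm 1D}[f,a]=\sigma$. With a fixed cutoff, interpolate between $(f,a)$ and the required values on $[-M,-M+1]$ and $[M-1,M]$. On these intervals the energy density tends to zero uniformly as $M\to\infty$, and outside $[-M,M]$ it vanishes.
\end{proof}

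\section{Lower Bounds on the Energy Density}\label{sec:lower}

Write $\rho=|\psi|$ and
\[
j=\mathrm{Im}\big(\bar\psi\,\nabla_A\psi\big),\qquad J=2\,\mathrm{Re}(\nabla_A\psi)\times\mathrm{Im}(\nabla_A\psi).
\]
Then $|j|\le|\nabla_A\psi|$ and $|J|\le|\nabla_A\psi|^2$. The commutation relations of $\nabla_A$ give the usual identity
\begin{equation}\label{eq:curlj}
\curl j=J-\rho^2B
\end{equation}
in the sense of distributions. As in~\cite{COS,CGOS}, we use the Bogomol'nyi form of the energy density:
\begin{equation}\label{eq:e}
e:=\begin{cases}|\nabla_A\psi|^2-2hJ_3+\big(B_3-h(1-\rho^2)\big)^2+|B'|^2&\mbox{in }\Om,\\ |B-be_3|^2&\mbox{outside }\Om.\end{cases}
\end{equation}
On almost every horizontal slice of $\Om$ we have $\int B_3=bL^2$ and, by~\eqref{eq:curlj}, $\int J_3=\int\rho^2B_3$. Expanding the square we obtain
\[
\E[\psi,A]=\int_{\T_L^2\times\R}e.
\]
The first two terms in~\eqref{eq:e} add up to at least $(1-2h)|\nabla_A\psi|^2$, so $e\ge0$. For $\psi=f(x_1)$ and $A=a(x_1)e_2$, the density reduces to $e^{\rm 1D}[f,a]$.

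\begin{pro}[\textbf{Compactness and local lower bound}]\label{pro:lower}\mbox{}\\
Let $T\to\infty$ and $\ell/T^{2/3}\to1$. Let $\omega$ be either a fixed torus with $\ell\omega=\T_L^2$, or a fixed open square with $\ell\omega\subset\T_L^2$. Assume that $\int_{\ell\omega\times\R}e=O(\ell T)$.

Then, along a subsequence, $\chi_T\to\chi$ in $L^1$ and $m_T\rightharpoonup m$ in $L^2$, where $(\chi,m)$ is a pattern on $\omega$. For every nonnegative $\xi\in C_c^\infty(\omega\times(0,1))$,
\begin{align}
\liminf\frac1{\ell T}\int\xi_T\big(e-|B'|^2\big)&\ge\sigma\int\xi\,|D'\chi|,\label{eq:lbwall}\\
\liminf\frac1{\ell T}\int\xi_T|B'|^2&\ge h^2\int\xi\,|m|^2.\label{eq:lbfield}
\end{align}
\end{pro}

The constant $\sigma$ comes from the following estimate.

\begin{lem}[\textbf{Reduction to the cost function}]\label{lem:calib}\mbox{}\\
For every configuration and every nonnegative $\xi\in C_c^\infty(\Om)$,
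\begin{equation}\label{eq:calib}
\int\xi\big(e-|B'|^2\big)\ge\int\xi\big\{K(\rho)|\nabla'\rho|^2+W(\rho)\big\}-\int|\nabla'\xi|\,|\nabla_A\psi|.
\end{equation}
\end{lem}

\begin{proof}
Where $\rho>0$ we have $\nabla_A\psi=(\psi/\rho)(\nabla\rho+ip)$ with $p=j/\rho$. There
\[
|\nabla_A'\psi|^2=|\nabla'\rho|^2+|p'|^2,\qquad J_3=2(\dd_1\rho\,p_2-\dd_2\rho\,p_1).
\]
Both $\nabla\rho$ and $J$ vanish a.e.\ where $\rho\in\{0,1\}$, and terms containing them are understood to be zero on that set.

Let $g(\rho)=\Phi(\rho)/\rho^2$. Lemma~\ref{lem:cost} gives $0\le g\le1/2$ and $|\rho\dot g|\le1$. From~\eqref{eq:curlj},
\begin{equation}\label{eq:curlg}
\big(\curl(g(\rho)j)\big)_3=\Big(g+\frac{\rho\dot g}2\Big)J_3-\Phi B_3=\frac{\dot\Phi}{2\rho}J_3-\Phi B_3.
\end{equation}
To justify this, replace $g(\rho)$ by $g(\max(\rho,\delta))$. The latter belongs to $H^1\cap L^\infty$ and is thus an admissible multiplier in~\eqref{eq:curlj}. Then let $\delta\to0$ by dominated convergence.

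Combining~\eqref{eq:curlj}, \eqref{eq:e} and~\eqref{eq:curlg} we get
\[
e-|B'|^2-2\big(\curl((g-h)j)\big)_3=|\nabla_A\psi|^2-\frac{\dot\Phi}\rho J_3+(B_3-h+\Phi)^2+W(\rho).
\]
The first two terms on the right are bounded below by
\[
|\nabla'\rho|^2+|p'|^2-2\frac{\dot\Phi}\rho|\nabla'\rho||p'|\ge K(\rho)|\nabla'\rho|^2.
\]
It remains to test against $\xi$ and use $2|g-h|\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:lower}]
\textbf{Step 1.} We first prove compactness and the two inequalities. The region $\ell\omega\times(0,T)$ has volume $O(\ell^2T)$. By the energy bound, $m_T$ is bounded in $L^2$, $\beta_T-\chi_T\to0$ in $L^2$, and
\begin{equation}\label{eq:cutoff}
\int|\nabla\xi_T|\,|\nabla_A\psi|\le C\ell^{-1}(\ell^2T)^{1/2}(\ell T)^{1/2}=o(\ell T).
\end{equation}
Set $\Xi(\rho)=2\int_\rho^1\sqrt{KW}$ and $u_T(y)=\Xi(\rho(x))/\sigma$. Since $K|\nabla'\rho|^2+W\ge|\nabla'\Xi(\rho)|$, Lemma~\ref{lem:calib} gives
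\begin{equation}\label{eq:MM}
\frac1{\ell T}\int\xi_T\big(e-|B'|^2\big)\ge\max\Big\{\int\xi\,|\nabla'u_T|\,\diff y,\ \ell\int\xi\,W(\rho)\,\diff y\Big\}-o(1).
\end{equation}
Hence $\dist(\rho,\{0,1\})\to0$ in measure in the variable $y$. As $\Xi(0)=\sigma$ and $\Xi(1)=0$, it follows that $u_T-\chi_T\to0$ in $L^2$.

Mollify $\beta_T$ horizontally on a fixed scale $\delta$. The result is locally bounded in $H^1$, because $\dd_z\beta_T=-\dive'm_T$. By~\eqref{eq:MM} it is locally within $C\delta+o(1)$ of $\chi_T$ in $L^1$. The bounded sequence $\chi_T$ is therefore precompact in $L^1$. Extract limits $\chi$ and $m$; then $\chi$ takes values in $\{0,1\}$. Inequalities~\eqref{eq:lbwall} and~\eqref{eq:lbfield} follow by lower semicontinuity from~\eqref{eq:MM} and from
\[
\frac1{\ell T}\int\xi_T|B'|^2=\frac{\ell^3}{T^2}\,h^2\int\xi|m_T|^2.
\]

\noindent\textbf{Step 2.} We check~\eqref{eq:pattern}. By~\eqref{eq:curlj} and~\eqref{eq:cutoff},
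\[
\Big|\int\xi(1-\chi_T)m_T\,\diff y\Big|=\frac1{h\ell^3}\Big|\int\xi_T\rho^2B'\,\diff x\Big|\le\frac{C\ell T}{\ell^3}\to0,
\]
so $(1-\chi)m=0$.

Now let $\xi\in C_c^\infty(\omega\times[0,1])$. Extend $\xi_T$ outside the plate by multiplying its value on the nearest face by $(1-\dist(x,\Om)/\ell)_+$, and test $\dive(B-be_3)=0$ with this function. The plate contributes
\[
h\ell^2\int\big\{(\beta_T-\phi)\dd_z\xi+m_T\cdot\nabla'\xi\big\}\,\diff y.
\]
The exterior contributes at most $C\ell^{1/2}(\ell T)^{1/2}=o(\ell^2)$. Dividing by $h\ell^2$ gives the second condition in the limit.
\end{proof}

\section{From Patterns to Order Parameters}\label{sec:upper}

We allow the pattern to be repeated any number of times, as needed for Theorem~\ref{teo:main}. Only the total flux $bL^2$ is assumed to be quantized. Throughout,
\[
\Sigma:=L^2T^{1/3}.
\]

\begin{pro}[\textbf{Trial states}]\label{pro:upper}\mbox{}\\
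Let $(\chi,m)$ be a pattern of finite energy on $\T^2_\lambda$. Let $T\to\infty$ and $L=k\lambda\ell$, where $\ell/T^{2/3}\to1$ and the integer $k\ge1$ may depend on $T$. There are configurations such that
\begin{equation}\label{eq:upper}
\limsup\,\Sigma^{-1}\E[\psi,A]\le\lambda^{-2}\F_{\sigma,h}[\chi,m].
\end{equation}
If $k=1$ they also satisfy $\chi_T\to\chi$ and $m_T\to m$ in $L^1$.
\end{pro}

We first transfer the pattern to the plate. Choose the representative of $\chi$ that is weakly continuous in $z$, extend it periodically, and let $N=\{x\in\Om:\chi(y)=1\}$. Set
\[
B^0(x):=h\Big(\frac\ell T\,m(y),\,\chi(y)\Big)\ \mbox{ in }\Om,\qquad B^0:=be_3\ \mbox{ outside }\Om.
\]
By~\eqref{eq:pattern}, $\dive B^0=0$ on $\T_L^2\times\R$, and $(B^0)'$ vanishes outside $N$. The measures $P:=|D'\one_N|$ and $V:=|(B^0)'|^2\diff x$ satisfy
\begin{equation}\label{eq:PV}
\frac{P(\Om)}\Sigma\to\frac1{\lambda^2}\int|D'\chi|,\qquad \frac{V(\Om)}\Sigma\to\frac{h^2}{\lambda^2}\int|m|^2.
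\end{equation}
For every set $E$ and every $s>0$ we have $V(E)\le(hs\ell/T)^2|E|+C\Sigma\int_{\{|m|>s\}}|m|^2$. Therefore
\begin{equation}\label{eq:equi}
|E|=O(\Sigma)\quad\Longrightarrow\quad V(E)=o(\Sigma).
\end{equation}

Fix $R\ge10$ and tile $\T_L^2\times\R$ by a grid of closed cubes of side $r\in[R/2,R]$. For a cube $Q$, let $Q^+$ be the union of the cubes that meet it. Let $Q^*$ and $Q^{**}$ be the concentric cubes of sides $100R$ and $200R$. We call $Q$ \emph{interior} if $Q^{**}\subset\Om$. The symbols $O$ and $o$ refer to $T\to\infty$ at fixed $R$. Constants $C_R$ may depend on $R$, while constants $C$ do not.

Two lemmas are needed. The first one says that, on the scale of the grid, the pattern is flat and vertical up to a negligible error.

\begin{lem}[\textbf{Flatness on the microscopic scale}]\label{lem:flat}\mbox{}\\
To each interior cube one can assign a set $H_Q$, equal to $\emptyset$, to $\R^3$, or to a half-space with horizontal normal, so that the last case occurs for $O(\Sigma)$ cubes and
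\[
\sum_Q\eps_Q=o(\Sigma),\qquad\mbox{where }\ \eps_Q:=|(N\triangle H_Q)\cap Q^*|.
\]
\end{lem}

\begin{proof}
Fix a small $\delta>0$. Let $U$ be $Q^*$ or $Q^{**}$, with base $U'$, and suppose that $V(U)\le\delta$. For $\xi\in C_c^1(U')$, the equation $\dive B^0=0$ shows that, over the height of $U$,
\begin{equation}\label{eq:osc}
\operatorname*{osc}_{x_3}\int_{U'}\xi\,\one_N\,\diff x'\le C_R\|\nabla\xi\|_\infty\sqrt\delta.
\end{equation}
Take first a fixed $\xi\ge0$ of integral one. For small $\delta$, the weighted mean of $\one_N$ is either at most $2/3$ at all heights or at least $1/3$ at all heights. The Poincar\'e inequality in $BV(U')$, integrated in $x_3$, then gives
\begin{equation}\label{eq:iso}
\min\big\{|U\cap N|,\,|U\setminus N|\big\}\le C_RP(U).
\end{equation}

Consider only heights at which the slice of $\chi$ is an indicator function of finite perimeter; these have full measure. Call a point $x$ at such a height \emph{flat} if, in the horizontal disc of radius $300R$ centered at $x$, the slice of $N$ differs by an area at most $\delta$ from a half-plane whose boundary contains $x$. By De Giorgi's theorem~\cite[Theorem 3.59]{AFP}, the blow-ups of a set of finite perimeter at a point of its reduced boundary converge in $L^1_{\rm loc}$ to a half-plane. Apply this to the slices of the fixed function $\chi$. By dominated convergence, the non-flat points have $P$-measure $o(\Sigma)$.

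We distinguish three kinds of interior cubes.

(a) $V(Q^{**})>\delta$. There are $O(\Sigma)$ such cubes by~\eqref{eq:PV}, and hence only $o(\Sigma)$ by~\eqref{eq:equi}. We take $H_Q=\emptyset$. They contribute $o(\Sigma)$ to the sum.

(b) $V(Q^{**})\le\delta$ and $Q^*$ contains no flat point. By~\eqref{eq:iso}, one of the choices $H_Q=\emptyset$, $H_Q=\R^3$ gives $\eps_Q\le C_RP(Q^*)$. These cubes also contribute $o(\Sigma)$.

(c) $V(Q^{**})\le\delta$ and $Q^*$ contains a flat point. Let $H_Q$ be the vertical extension of the corresponding half-plane. Use~\eqref{eq:osc} on $Q^{**}$, with a function $\xi$ such that $|\xi|\le1$, $|\nabla\xi|\le C\delta^{-1/4}$, and $\xi=1-2\cdot\one_{H_Q}$ outside an area $C_R\delta^{1/4}$. Since
\[
(1-2\cdot\one_{H_Q})(\one_N-\one_{H_Q})=\one_{N\triangle H_Q},
\]
comparison with the height of the flat point gives $|(N\triangle H_Q)\cap Q^{**}|\le C_R\delta^{1/4}$. For small $\delta$, both phases thus have volume at least one in $Q^{**}$, and~\eqref{eq:iso} yields $P(Q^{**})\ge1/C_R$. There are therefore at most $C_R\Sigma$ cubes of this kind, with $C_R$ independent of $\delta$.

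In total $\limsup\Sigma^{-1}\sum\eps_Q\le C_R\delta^{1/4}$. We conclude by letting $\delta$ tend to zero slowly with $T$.
\end{proof}

The second lemma turns a potential whose field is small on a family of cubes into a pure gauge on most of them. No assumption is made on the topology of the family. We call a potential \emph{admissible} if it is smooth and differs from $bx_1e_2$ by a periodic field.

\begin{lem}[\textbf{Flux quantization}]\label{lem:quant}\mbox{}\\
Let $A^0$ be admissible and $G=\curl A^0$. Let $\Sc$ be a finite family of cubes and $U^+=\bigcup_{Q\in\Sc}Q^+$. There exist an admissible $A^1$ and a subfamily $\Sc'\subset\Sc$ such that:
\begin{enumerate}
\item $Z:=\curl(A^1-A^0)$ vanishes outside $U^+$, and $|Z|\le C\big(r^{-2}+\sup_{U^+}|G|\big)$;
\item $\#(\Sc\setminus\Sc')\le Cr^2\sum_{Q\in\Sc}\sup_Q|G|$;
\item on the union of the cubes of $\Sc'$ there is a continuous function $\eta$, of modulus one and obeying~\eqref{eq:per}, such that $\nabla_{A^1}\eta=0$ and $\curl A^1=0$ in each of these cubes.
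\end{enumerate}
\end{lem}

\begin{proof}
We identify potentials with $1$-forms and fields with $2$-forms. All cochains are defined on the grid of $\T_L^2\times\R$.

\medskip
\noindent\textbf{Step 1.} We recall a smooth version of Whitney's construction. On a grid interval $[t_0,t_1]$, let $\theta$ be a rescaled copy of a fixed smooth function, equal to $0$ near $t_0$ and to $1$ near $t_1$. For a smooth function $u$ set, on this interval,
\[
\pi_0u=(1-\theta)u(t_0)+\theta u(t_1),\qquad \pi_1u=\dot\theta\int_{t_0}^{t_1}u,\qquad Iu(t)=\int_{t_0}^tu-\theta(t)\int_{t_0}^{t_1}u.
\]
These functions are smooth across grid points, and $I\dot u=u-\pi_0u$, $\frac{\diff}{\diff t}Iu=u-\pi_1u$.

Write a form as $\mu+\diff x_i\wedge\nu$, with $\mu,\nu$ free of $\diff x_i$. Acting on coefficients in the variable $x_i$, let $\Pi_i$ map it to $\pi_0\mu+\diff x_i\wedge\pi_1\nu$, and let $\Ho_i$ map it to $I\nu$. Then $1-\Pi_i=\diff\Ho_i+\Ho_i\diff$. With $\Pi=\Pi_1\Pi_2\Pi_3$ and $\Ho=\Ho_1+\Pi_1\Ho_2+\Pi_1\Pi_2\Ho_3$, and since $\diff G=0$, we obtain
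\begin{equation}\label{eq:homotopy}
G-\Pi G=\diff\Ho G,\qquad \sup_Q|\Pi G|+r^{-1}\sup_Q|\Ho G|\le C\sup_Q|G|\quad\mbox{for every cube }Q.
\end{equation}

The image of a $p$-form under $\Pi$ depends only on the cochain $\alpha$ of its integrals over the $p$-cells. The same formulas define a smooth form $\Wh\alpha$ for every $p$-cochain $\alpha$. Its integrals over the $p$-cells are given by $\alpha$, and $\diff\Wh=\Wh\diff$. On a cube $Q$ we have $|\Wh\alpha|\le Cr^{-p}\max|\alpha|$, the maximum being over the cells of $Q$. In particular $\Pi G=\Wh\varphi$, where $\varphi$ is the cochain of the fluxes of $G$.

\medskip
\noindent\textbf{Step 2.} Let $U$ be the union of the cubes of $\Sc$. Choose a smooth cutoff $\zeta$, equal to one on $U$ and supported in $U^+$, with $|\nabla\zeta|\le C/r$. The potential $\hat A=A^0-\zeta\Ho G$ has field $\Wh\varphi$ on $U$.

Choose unit complex numbers $\eta_v$ at the vertices, obeying~\eqref{eq:per}. This is possible because $bL^2\in2\pi\N$. For an edge $[v,v']\subset U$, oriented along a coordinate axis, define $\alpha([v,v'])\in(-\pi,\pi]$ by
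\[
e^{i\alpha([v,v'])}=\eta_v\,\bar\eta_{v'}\exp\Big(i\int_v^{v'}\hat A\Big).
\]
The right-hand side is periodic. Put $\alpha=0$ on the other edges, and let $w=\diff\alpha$. By Stokes' formula, $\varphi-w\in2\pi\Z$ on every face contained in $U$.

\medskip
\noindent\textbf{Step 3.} We round $w$. A $2$-cocycle is a circulation on the dual graph, whose vertices are the cubes and whose edges are the faces. Every finitely supported circulation is a convex combination of integer circulations, each obtained by rounding the value on every edge up or down. Indeed, the edges with non-integer value, if there are any, contain a cycle. Push flow around it, in either direction, until one more value becomes an integer. The original circulation is a convex combination of the two results, and one concludes by induction.

Applying this to $w/2\pi$ gives a random cocycle $\hat w$ with values in $2\pi\Z$ such that
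\[
|\hat w-w|<2\pi,\qquad \mathbb{E}\hat w=w.
\]
In particular $\hat w$ vanishes wherever $w$ does. On a face in $U$, the number $n=\varphi-w+\hat w$ belongs to $2\pi\Z$ and satisfies $|n-\varphi|<2\pi$. It is therefore zero or of the same sign as $\varphi$, so that $\mathbb{E}|n|=|\mathbb{E}n|=|\varphi|$. Fix a realization with $\sum|n|\le\sum|\varphi|$, both sums running over the faces in $U$. Let $\Sc'$ consist of the cubes of $\Sc$ on all faces of which $n=0$. Then (2) holds.

\medskip
\noindent\textbf{Step 4.} The group $H^2(\T_L^2\times\R;\Z)\simeq\Z$ is detected by the flux through a horizontal torus. For $\hat w$ this flux is zero, as one sees far from its support. Hence $\hat w=\diff\hat\alpha$, where $\hat\alpha$ takes values in $2\pi\Z$. Set
\[
A^1:=\hat A+\Wh(\hat\alpha-\alpha).
\]
Then $Z=-\diff(\zeta\Ho G)+\Wh(\hat w-w)$. A face on which $w\neq0$ has an edge in $U$, so $Z$ is supported in $U^+$. The bound in (1) follows from Step 1.

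On $U$ the field of $A^1$ is $\Wh n$, which vanishes on the cubes of $\Sc'$. Along every edge in $U$ we have $\eta_v\exp(i\int_v^{v'}A^1)=\eta_{v'}$. On $Q\in\Sc'$ we may thus define $\eta(x)=\eta_v\exp(i\int_v^xA^1)$, independently of the vertex $v\in Q$ and of the path in $Q$. The definitions agree where two cubes meet, which proves (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:upper}]
Fix $\tilde\sigma>\sigma$, take $M,\tilde f,\tilde a$ from Lemma~\ref{lem:trunc}, and let $R\ge10M$. The constants $C_R$ may depend on this profile.

\medskip
\noindent\textbf{Step 1.} We construct a substitute for the distance to the wall. Let $\varrho$ be a smooth radial probability density on $\R^3$, positive exactly on the open unit ball, and let $\varrho_{20R}$ be its rescaling to radius $20R$. The function $\Theta(t)=\int_{\{x_1<t\}}\varrho$ is a diffeomorphism from $(-1,1)$ onto $(0,1)$. Choose a smooth nondecreasing $\mathcal T:[0,1]\to\R$ with $\mathcal T(\Theta(t/20R))=t$ for $|t|\le10R$, and define
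\[
\tau:=\mathcal T(\one_N*\varrho_{20R}),\qquad B^*:=B^0*\varrho.
\]

For an interior cube, let $t_Q$ be the signed distance to $\dd H_Q$, positive in $H_Q$. We set $t_Q=-\infty$ if $H_Q=\emptyset$, and $t_Q=+\infty$ if $H_Q=\R^3$. The function $\tau_Q:=\mathcal T(\Theta(t_Q/20R))$ is nondecreasing in $t_Q$ and equals $t_Q$ where $|t_Q|\le10R$. On $Q^+$ the convolutions involve only points of $Q^*$, so
\begin{equation}\label{eq:close}
\|\tau-\tau_Q\|_{C^2(Q^+)}+\|B_3^*-h\Theta(t_Q)\|_{C^1(Q^+)}\le C_R\,\eps_Q.
\end{equation}
Because $(B^0)'$ vanishes outside $N$, we also have
\begin{equation}\label{eq:close2}
\sup_{Q^+}|(B^*)'|\le Cv_Q,\qquad v_Q:=|N\cap Q^*|^{1/2}\,V(Q^*)^{1/2}.
\end{equation}

Put $\gamma_Q=\eps_Q$ if $H_Q=\R^3$, and $\gamma_Q=\eps_Q+v_Q$ otherwise. We claim that
\begin{equation}\label{eq:gamma}
\sum_Q\gamma_Q=o(\Sigma).
\end{equation}
Over the cubes with $H_Q=\emptyset$, Cauchy-Schwarz gives $\sum v_Q\le C(\sum\eps_Q)^{1/2}V(\Om)^{1/2}=o(\Sigma)$. Over the $O(\Sigma)$ cubes carrying a half-space, it gives $\sum v_Q\le C_R\Sigma^{1/2}(\sum V(Q^*))^{1/2}$, which is $o(\Sigma)$ by~\eqref{eq:equi}. This proves~\eqref{eq:gamma}.

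Next, for every fixed smooth $w\ge0$ supported in $[-9R,9R]$,
\begin{equation}\label{eq:weight}
\sum_{Q\ \rm interior}\int_Qw(t_Q)\le P(\Om)\int_\R w+o(\Sigma).
\end{equation}
To see this, let $Y$ be the compactly supported primitive of $w-(\int w)\dot\Theta$. By~\eqref{eq:close}, on every interior cube,
\[
w(t_Q)=\Big(\int w\Big)\,\big|\nabla'(\one_N*\varrho)\big|+\dive'\big(Y(\tau)\nabla'\tau\big)+O(\eps_Q).
\]
The interior cubes fill a horizontal slab, so the divergence integrates to zero. Moreover $\int|\nabla'(\one_N*\varrho)|\le P(\Om)$, and~\eqref{eq:weight} follows.

\medskip
\noindent\textbf{Step 2.} We define the trial state. The function $a^*(t)=h\int_{-\infty}^t\Theta$ vanishes for $t\le-1$ and equals $ht$ for $t\ge1$. With $\nabla^\perp=(-\dd_2,\dd_1,0)$, set
\[
q:=\tilde a(\tau)\nabla^\perp\tau,\qquad q^*:=a^*(\tau)\nabla^\perp\tau.
\]
These fields are bounded in $C^1$ by $C_R$, and they coincide where $|\tau|\ge M$. The field $B^*-be_3$ is divergence free and has no flux through horizontal tori. Hence $B^*=\curl A^*$ for an admissible $A^*$. Let
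\[
A^0:=A^*-q^*,\qquad G=B^*-\curl q^*.
\]

Call an interior cube \emph{good} if $\gamma_Q\le\gamma_0$, where $\gamma_0>0$ is independent of $T$ and is chosen below. Let $\Sc$ be the family of good cubes with $\min_Qt_Q\le M+1$, and let $\mathcal N$ be the family of the other good cubes.

If $Q\in\Sc$, then $t_Q\le4R$ on $Q^+$, and so $\curl\big(a^*(\tau_Q)\nabla^\perp\tau_Q\big)=h\Theta(t_Q)e_3$ there. By~\eqref{eq:close} and~\eqref{eq:close2},
\[
\sup_{Q^+}|G|\le C_R\gamma_Q\qquad\mbox{for }Q\in\Sc.
\]
We choose $\gamma_0$ so small that this is at most $R^{-2}$, and that $|\tau-\tau_Q|\le1$ on $Q^+$ for all good cubes. On the cubes of $\mathcal N$ we then have $\tau\ge M$, hence $\tilde f(\tau)=0$ and $q=q^*$.

Lemma~\ref{lem:quant} now provides $A^1$, $\Sc'$ and $\eta$, with
\[
|Z|\le CR^{-2},\qquad \#(\Sc\setminus\Sc')=o(\Sigma).
\]
Call a cube \emph{bad} if $Q^*$ meets $\Om$ and $Q\notin\Sc'\cup\mathcal N$. At most $C_RL^2$ bad cubes are not interior. By~\eqref{eq:gamma}, there are thus $o(\Sigma)$ bad cubes in all. Let $\zeta$ be the minimum of $1$ and of the distance to the bad cubes, and set
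\begin{equation}\label{eq:trial}
A:=A^1+q,\qquad \psi:=\begin{cases}\zeta\,\tilde f(\tau)\,\eta&\mbox{on the cubes of }\Sc',\\0&\mbox{elsewhere}.\end{cases}
\end{equation}
The factor $\zeta\tilde f(\tau)$ vanishes on the bad cubes and on the cubes of $\mathcal N$. Therefore $\psi$ is locally Lipschitz, and $(\psi,A)$ is an allowed configuration. Its field is
\begin{equation}\label{eq:B}
B=B^*+Z+\curl(q-q^*).
\end{equation}

\noindent\textbf{Step 3.} We estimate the energy cube by cube. If $Q^*$ does not meet $\Om$, then $B=be_3$ and $e=0$ on $Q$.

Everywhere $|\nabla_A\psi|\le C_R$, $|B-B^*|\le C_R$ and $0\le B_3^*\le h$, so that $e\le C_R(1+|(B^*)'|^2)$. By~\eqref{eq:equi}, the bad cubes and their neighbors contribute $o(\Sigma)$.

On the remaining cubes of $\Sc'$ we have $\zeta=1$, and $(\psi,A)$ is gauge equivalent to $(\tilde f(\tau),q)$. There $e$ is a smooth function of $\tau$ and of its first two derivatives. By~\eqref{eq:close},
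\[
e=e^{\rm 1D}[\tilde f,\tilde a](t_Q)+O(\eps_Q).
\]
By~\eqref{eq:weight}, these cubes contribute at most $\tilde\sigma P(\Om)+o(\Sigma)$.

On the cubes of $\mathcal N$ we have $\psi=0$ and $e=|B^*-he_3+Z|^2$. Jensen's inequality and~\eqref{eq:close} give
\[
\sum_{Q\in\mathcal N}\int_Q|B^*-he_3|^2\le V(\Om)+o(\Sigma).
\]
If $Z$ does not vanish on $Q\in\mathcal N$, then $Q$ touches a cube of $\Sc$. Hence $\tau\le4R+1$ on $Q$, which forces $0\le t_Q\le5R$ on $Q$. By~\eqref{eq:weight}, such cubes have total volume at most $CR\,P(\Om)+o(\Sigma)$. Thus
\[
\sum_{Q\in\mathcal N}\int_Q|Z|^2\le CR^{-3}P(\Om)+o(\Sigma).
\]
Adding up,
\begin{equation}\label{eq:total}
\E[\psi,A]\le\tilde\sigma P(\Om)+\Big(V(\Om)^{1/2}+CR^{-3/2}P(\Om)^{1/2}\Big)^2+o(\Sigma).
\end{equation}

\noindent\textbf{Step 4.} We identify the limit when $k=1$. On a good cube with $H_Q=\R^3$, Step 3 shows that $B=B^*$. On a cube of $\Sc'$ with $H_Q=\emptyset$, we have $B=0$ and $|B^*|\le C_R\gamma_Q$. Only $O(\Sigma)$ other cubes meet $\Om$. Hence $\|B-B^*\|_{L^1(\Om)}=O(\ell T)$.

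After the rescaling~\eqref{eq:rescale}, this gives an $L^1$ error $O(1/\ell)$ in $\beta_T$ and $O(T/\ell^2)=o(1)$ in $m_T$. The rescaled $B^*$ is a mollification of $(m,\chi)$ on vanishing scales. So $\beta_T\to\chi$ and $m_T\to m$ in $L^1$, and $\chi_T-\beta_T\to0$ by the energy bound.

Finally, insert~\eqref{eq:PV} in~\eqref{eq:total}, let $R\to\infty$ and then $\tilde\sigma\to\sigma$, and take a diagonal sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:gamma}]
Item (1) is Proposition~\ref{pro:lower}, with $\xi\uparrow1$. Item (2) follows from Proposition~\ref{pro:upper} and item (1), since $\Sigma/(\ell T)\to\lambda^2$.

Together they imply that limits of almost minimizers minimize $\F_{\sigma,h}$ and that the energies converge. By~\eqref{eq:lbwall} and~\eqref{eq:lbfield}, any weak limit of the rescaled energy densities dominates the measure $\sigma|D'\chi|+h^2|m|^2\diff y$. Its mass is not larger, so the two measures coincide. This is~\eqref{eq:local}. For the same reason neither of the two lower bounds can be strict as $\xi\uparrow1$. Hence $\|m_T\|_2\to\|m\|_2$, and $m_T$ converges strongly.
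\end{proof}

\section{The Limit of Wide Plates}\label{sec:wide}

A pattern can be dilated horizontally to $\big(\chi(y'/t,z),\,t\,m(y'/t,z)\big)$. Per unit area, this multiplies the two terms of~\eqref{eq:F} by $t^{-1}$ and $t^2$ respectively. The choice $t^3=\sigma/h^2$ gives
\begin{equation}\label{eq:scaling}
\frac{\F_{\sigma,h}[\mbox{dilated pattern}]}{|t\omega|}=(\sigma h)^{2/3}\,\frac{\F_{1,1}[\chi,m]}{|\omega|}.
\end{equation}
It is thus enough to study $\F_{1,1}$. We must show that letting flux escape through the sides of a large square does not lower the energy per unit area.

\begin{pro}[\textbf{Free versus periodic lateral conditions}]\label{pro:free}\mbox{}\\
We have $0<c(\phi)<\infty$ and
\[
\liminf_{\lambda\to\infty}\ \lambda^{-2}\inf\big\{\F_{1,1}[\chi,m]:(\chi,m)\mbox{ is a pattern on }(0,\lambda)^2\big\}\ge c(\phi).
\]
\end{pro}

We work in the lower half of the plate. A \emph{half-pattern} on a rectangle $O$, with \emph{inflow} $g\in L^2(\dd O\times(0,\frac12))$, is a pair $(\chi,m)$ on $O\times(0,\frac12)$ with $\chi\in\{0,1\}$, $m\in L^2$, $(1-\chi)m=0$ and
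\[
\int\big\{(\chi-\phi)\dd_z\xi+m\cdot\nabla'\xi\big\}=-\int_0^{1/2}\!\!\int_{\dd O}g\,\xi\qquad\mbox{for all }\xi\in C_c^\infty\big(\overline O\times[0,\tfrac12)\big).
\]
Its energy is $\int|D'\chi|+\int|m|^2$. Half-patterns with opposite inflows on a common side can be glued, at a cost bounded by the length of that side. A half-pattern without inflow on a square defines one on the torus. Reflecting the latter in $z=\frac12$, with $\chi$ even and $m$ odd, produces a pattern of twice the energy.

\begin{lem}[\textbf{Absorption of a lateral flux}]\label{lem:absorb}\mbox{}\\
There are $c_0,C>0$, depending only on $\phi$, with the following property. Let $s\ge2$ and $O=(0,2s)\times(0,s)$. Let $g$ be supported on the side $\{y_1=0\}$, with $\|g\|_2\le c_0s^{3/2}$. Then there is a half-pattern on $O$ with inflow $g$ and energy at most $C(s^2+s\|g\|_2^2)$.
\end{lem}

\begin{proof}
The right half of $O$ will store the flux, and the left half will carry it there.

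\medskip
\noindent\textbf{Step 1.} We start from a branched laminate of Landau's type, with variable volume fraction. Let $u\in H^1(0,\frac12)$ take values in a fixed compact subset of $(0,1)$. Choose $r_0\in[\frac12,1]$ with $s/(2r_0)\in\N$, and set $r_l=2^{-l}r_0$, $z_l=3^{-l}/2$ for $l\ge0$. For $z\in[z_{l+1},z_l]$ put
\[
\theta=\frac{z_l-z}{z_l-z_{l+1}},\qquad \mu=(1-\theta)u(z)+\theta.
\]
On $[0,s/2]$, let $n(\cdot,z)$ be the $r_l$-periodic indicator function of
\[
[0,\,u\,r_{l+1}]\cup[\mu\,r_{l+1},\,(\mu+u)\,r_{l+1}].
\]
Extend it to $[0,s]$ by reflection about $s/2$. The definitions match at each $z_l$. We have $\int_0^sn=su$, and $n\rightharpoonup u(0)$ as $z\to0$.

On each of the above intervals, let $p(\cdot,z)$ be the affine function equal at the endpoints to their velocities. Let $p=0$ elsewhere. Then, writing $t$ for the variable in $[0,s]$,
\[
\dd_zn+\dd_tp=\frac{\dot u}u\,n,\qquad p(0,z)=p(s,z)=0,\qquad |p|\le Cr_l\big(3^l+|\dot u|\big).
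\]
Since the series $\sum(2/3)^l$ and $\sum(3/4)^l$ converge,
\begin{equation}\label{eq:laminate}
\int|D_tn|+\int p^2\le Cs\big(1+\|\dot u\|_2^2\big).
\end{equation}

\noindent\textbf{Step 2.} In the right half of $O$ we take
\[
u(z)=\phi+s^{-2}\int_0^z\!\!\int_0^sg.
\]
Then $\|\dot u\|_2\le s^{-3/2}\|g\|_2\le c_0$, so Step 1 applies if $c_0$ is small. Set
\[
\chi=n(y_2,z),\qquad m=\Big((2s-y_1)\frac{\dot u}u\,n(y_2,z),\ p(y_2,z)\Big).
\]
This half-pattern has energy at most $C(s^2+s^4\|\dot u\|_2^2)\le C(s^2+s\|g\|_2^2)$. Its only inflow is $\tilde g=s\,n\,\dot u/u$, through $\{y_1=s\}$. For almost every $z$ we have $\int_0^s\tilde g=\int_0^sg$, and $\|\tilde g\|_2\le C\|g\|_2$.

\medskip
\noindent\textbf{Step 3.} In the left half we use Step 1 with the constant $u=1-\sqrt{1-\phi}$. Writing $n_i=n(y_i,z)$ and $p_i=p(y_i,z)$, set
\[
\chi=1-(1-n_1)(1-n_2),\qquad m=\big(p_1(1-n_2),\,(1-n_1)p_2\big).
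\]
This is a half-pattern without inflow, of energy at most $Cs^2$. For $z\in[z_{l+1},z_l]$, the set $\{\chi=0\}$ consists of rectangles with sides at most $2r_l$. They are separated from each other, and from the boundary of the square, by normal strips of width at least $ur_{l+1}$.

For each $z$, solve the Neumann problem in $(0,s)^2$ to get a divergence free field $X$ with inflow $g$ on the left, outflow $\tilde g$ on the right, and no flux elsewhere. The trace inequality gives $\|X\|_2^2\le Cs\|g\|_2^2$ after integration in $z$. Write $X=\nabla^\perp S$.

Enlarge each superconducting rectangle by $ur_{l+1}/3$ on every side; the enlarged rectangles are disjoint. In each of them replace $S$ by $S-\zeta(S-\bar S)$. Here $\bar S$ is the mean of $S$ on the enlarged rectangle, and $\zeta$ is a cutoff supported in it, equal to one on the original rectangle, with $|\nabla\zeta|\le C/r_l$. The new field is divergence free, has the same boundary fluxes, and vanishes on $\{\chi=0\}$. By the Poincar\'e inequality its norm is at most $C\|X\|_2$. We add it to $m$ and glue the two halves.
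\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:free}]
Two blocks from Lemma~\ref{lem:absorb} with $g=0$ fill a square, so $c(\phi)<\infty$.

For positivity, consider a pattern on $\T_\lambda^2$ and let $\chi_1$ be the horizontal mollification of $\chi$ on scale one. Every slice of $\chi$ has mean $\phi$. Using~\eqref{eq:pattern},
\[
2\phi(1-\phi)\lambda^2=\|\chi-\phi\|_1\le\|\chi-\chi_1\|_1+\|\chi_1-\phi\|_1\le C\int|D'\chi|+C\lambda\|m\|_2.
\]
Hence $c(\phi)>0$.

For the last claim it suffices to consider a pattern on $(0,\lambda)^2$ with $\F_{1,1}[\chi,m]\le c(\phi)\lambda^2$. By symmetry we may assume that the lower half carries at most half of the energy. For almost every $\lambda_1<\lambda$, the restriction to the concentric square of side $\lambda_1$ is a half-pattern, whose inflow $g$ is the inward normal component of $m$. By Fubini's theorem we can choose $\lambda_1\in(\lambda-\lambda^{3/4},\lambda)$ so that
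\[
\|g\|_2^2\le C\lambda^{5/4}.
\]

Divide the sides of this square into segments of equal length $s\in[\sqrt\lambda,2\sqrt\lambda]$. For large $\lambda$ we have $\|g\|_2\le C\lambda^{5/8}\le c_0s^{3/2}$. Attach to each segment a block from Lemma~\ref{lem:absorb} with the opposite inflow, and fill the four corners with blocks without inflow. We obtain a half-pattern without inflow on a square of side $\lambda_1+4s$. The added energy is at most
\[
C\big(\lambda s+s\|g\|_2^2\big)\le C\lambda^{7/4}.
\]
After reflection, the definition of $c(\phi)$ gives
\[
c(\phi)\big(\lambda-\lambda^{3/4}\big)^2\le\F_{1,1}[\chi,m]+C\lambda^{7/4},
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Given a pattern of finite energy on $\T_\lambda^2$, apply Proposition~\ref{pro:upper} with $k=\lfloor L/(\lambda T^{2/3})\rfloor$ and $\ell=L/(k\lambda)$. Optimizing over $\lambda$ and over the pattern, and using~\eqref{eq:scaling}, we get
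\begin{equation}\label{eq:ub}
\limsup\,\Sigma^{-1}\inf\E\le c(\phi)(\sigma h)^{2/3}.
\end{equation}

Now take almost minimizers, fix $\theta\in(-1,1)$, and let $e_\theta=e+\theta|B'|^2\one_\Om$. This density lies between $(1-|\theta|)e$ and $2e$. Pass to a subsequence along which $\Sigma^{-1}\int e_\theta$ tends to its lower limit. Fix $\lambda$ and put $\ell=T^{2/3}$. By averaging over translations, there is a square $S\subset\T_L^2$ of side $\lambda\ell$ such that
\[
\frac1{\lambda^2\,\ell T}\int_{S\times\R}e_\theta\le\frac1\Sigma\int_{\T_L^2\times\R}e_\theta.
\]
After a translation and a change of gauge, Proposition~\ref{pro:lower} applies on $S$. The lower limit of the left-hand side is therefore at least the infimum of $\lambda^{-2}\F_{\sigma,h\sqrt{1+\theta}}$ over patterns on $(0,\lambda)^2$. Let $\lambda\to\infty$. By~\eqref{eq:scaling} and Proposition~\ref{pro:free},
\begin{equation}\label{eq:lb}
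\liminf\frac1\Sigma\Big(\E[\psi,A]+\theta\int_\Om|B'|^2\Big)\ge(1+\theta)^{1/3}\,c(\phi)(\sigma h)^{2/3}.
\end{equation}

For $\theta=0$, this and~\eqref{eq:ub} prove~\eqref{eq:main}. We may then subtract the limit of $\Sigma^{-1}\E$ from~\eqref{eq:lb} and divide by $\theta$. Letting $\theta\to0$ from the right and from the left gives~\eqref{eq:third}.
\end{proof}

\begin{thebibliography}{CHMO}

\bibitem[AFP]{AFP} \textsc{L. Ambrosio, N. Fusco, D. Pallara}, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem[CHMO]{CHMO} \textsc{S.J. Chapman, S.D. Howison, J.B. McLeod, J.R. Ockendon}, Normal/superconducting transitions in Landau-Ginzburg theory, \emph{Proc. Roy. Soc. Edinburgh A} \textbf{119} (1991).

\bibitem[CCKO]{CCKO} \textsc{R. Choksi, S. Conti, R.V. Kohn, F. Otto}, Ground state energy scaling laws during the onset and destruction of the intermediate state in a type I superconductor, \emph{Comm. Pure Appl. Math.} \textbf{61} (2008).

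\bibitem[CKO]{CKO} \textsc{R. Choksi, R.V. Kohn, F. Otto}, Energy minimization and flux domain structure in the intermediate state of a type-I superconductor, \emph{J. Nonlinear Sci.} \textbf{14} (2004).

\bibitem[CDL]{CDL} \textsc{S. Conti, C. De Lellis}, Sharp upper bounds for a variational problem with singular perturbation, \emph{Math. Ann.} \textbf{338} (2007).

\bibitem[CGOS]{CGOS} \textsc{S. Conti, M. Goldman, F. Otto, S. Serfaty}, A branched transport limit of the Ginzburg-Landau functional, \emph{J. \'Ec. polytech. Math.} \textbf{5} (2018).

\bibitem[COS]{COS} \textsc{S. Conti, F. Otto, S. Serfaty}, Branched microstructures in the Ginzburg-Landau model of type-I superconductors, \emph{SIAM J. Math. Anal.} \textbf{48} (2016).

\bibitem[CR1]{CR1} \textsc{M. Correggi, N. Rougerie}, On the Ginzburg-Landau functional in the surface superconductivity regime, \emph{Comm. Math. Phys.} \textbf{332} (2014).

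\bibitem[CR2]{CR2} \textsc{M. Correggi, N. Rougerie}, Boundary behavior of the Ginzburg-Landau order parameter in the surface superconductivity regime, \emph{Arch. Ration. Mech. Anal.} \textbf{219} (2016).

\bibitem[CR3]{CR3} \textsc{M. Correggi, N. Rougerie}, Effects of boundary curvature on surface superconductivity, \emph{Lett. Math. Phys.} \textbf{106} (2016).

\bibitem[CGZ]{CGZ} \textsc{A. Cosenza, M. Goldman, A. Zilio}, A $\Gamma$-convergence result for 2D type-I superconductors, arXiv:2504.19587 (2025).

\bibitem[HK]{HK} \textsc{A.J. Hoffman, J.B. Kruskal}, Integral boundary points of convex polyhedra, in \emph{Linear Inequalities and Related Systems}, Princeton University Press, 1956.

\bibitem[La]{La} \textsc{L.D. Landau}, On the theory of the intermediate state of superconductors, \emph{J. Phys. USSR} \textbf{7} (1943).

\bibitem[MM]{MM} \textsc{L. Modica, S. Mortola}, Un esempio di $\Gamma^-$-convergenza, \emph{Boll. Un. Mat. Ital. B} \textbf{14} (1977).

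\bibitem[OV]{OV} \textsc{F. Otto, T. Viehmann}, Domain branching in uniaxial ferromagnets: asymptotic behavior of the energy, \emph{Calc. Var. Partial Differential Equations} \textbf{38} (2010).

\bibitem[Po]{Po} \textsc{A. Poliakovsky}, Upper bounds for singular perturbation problems involving gradient fields, \emph{J. Eur. Math. Soc.} \textbf{9} (2007).

\bibitem[Wh]{Wh} \textsc{H. Whitney}, \emph{Geometric Integration Theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
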